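\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{fullpage}

\newcommand{\BQ}{\mathbb{Q}}\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BC}{\mathbb{C}}\newcommand{\BR}{\mathbb{R}}
\newcommand{\BH}{\mathbb{H}}\newcommand{\Fb}{\overline{\mathbb{F}}_p}
\newcommand{\CO}{\mathcal{O}}\newcommand{\CG}{\mathcal{G}}
\newcommand{\CX}{\mathcal{X}}\newcommand{\CE}{\mathcal{E}}
\newcommand{\msk}{\mathscr{K}}\newcommand{\msy}{\mathscr{Y}}
\newcommand{\fa}{\mathfrak{a}}\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fL}{\mathfrak{L}}\newcommand{\fP}{\mathfrak{P}}
\newcommand{\Gal}{\mathrm{Gal}}\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ig}{\mathrm{Ig}}
\DeclareMathOperator{\Nm}{Nm}\DeclareMathOperator{\sgn}{sgn}
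\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\ord}{ord}
\newcommand{\wh}{\widehat}\newcommand{\wt}{\widetilde}\newcommand{\ov}{\overline}
\font\cyr=wncyr10
\newcommand{\Sha}{\hbox{\cyr X}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{Non-vanishing of central Hecke $L$-values throughout the division towers of CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The paper combines Iwasawa theory with the geometry of CM points to show that central Hecke $L$-values are non-zero at every layer of a $p$-power division tower. Fix a totally real field $F$, a prime $p$, and an integer $N$. For all but finitely many CM quadratic extensions $K/F$ which split above $p$ and whose discriminant is square free away from a fixed set of primes, we prove that $L(\psi,1)\neq 0$ for every Hecke character $\psi$ of $K$ of weight one and conductor dividing $Np^\infty$. When $F=\BQ$, $N=1$ and $p=2$ or $3$, there are no exceptional fields at all. We also prove a conjecture of Coates and Li on twists of the Gross curves.
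\end{abstract}
\maketitle

\section{Introduction}

Let $F$ be a totally real field of degree $g$, and let $K$ be a totally imaginary quadratic extension of $F$. Write $D_F$ and $D_K$ for their discriminants. We say that a Hecke character $\psi$ of $K$ has \emph{weight one} if there is a CM type $\Phi$ of $K$ such that
$$
\psi((\alpha))=\alpha^\Phi:=\prod_{\sigma\in\Phi}\sigma(\alpha)
$$
whenever $\alpha$ is congruent to $1$ modulo the conductor of $\psi$. Then $L(\psi,s)$ is a factor of the $L$-series of an abelian variety over $K$ with complex multiplication, and its central point is $s=1$.

Take for a moment $K=\BQ(\sqrt{-q})$, with $q\equiv 3 \bmod 4$ a prime greater than $3$. Let $A$ be the Gross curve \cite{Gr} over the Hilbert class field $H$ of $K$, put $\beta=\sqrt{-q}$, and let $A^{(-\beta)}$ be the twist of $A$ by $H(\sqrt{-\beta})/H$. When $q\equiv7\bmod 8$, this twist has good reduction away from one prime $\fp$ of $K$ above $2$. Coates and Li \cite[Theorem 1.5]{CL} proved that its central $L$-value is non-zero over \emph{every} layer of the $\BZ_2$-extension of $H$ obtained from the $\BZ_2$-extension of $K$ unramified outside $\fp$. Their proof depends on the prime being $2$ and on certain class numbers being odd. Our aim is to show that the conclusion is a general phenomenon, which holds for every prime $p$, in every degree, and in all the $p$-ramified directions at once.

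Let $p$ be a prime and $N$ a positive integer. Let $\msk=\msk(F,p,N)$ be the set of totally imaginary quadratic extensions $K/F$ such that
\begin{itemize}
\item[(i)] every prime of $F$ above $p$ splits in $K$;
\item[(ii)] $\ell^2\nmid D_K$ for every prime $\ell\nmid NpD_F$.
\end{itemize}

\begin{thm}\label{main}
For all but finitely many $K\in\msk$, we have $L(\psi,1)\neq0$ for every Hecke character $\psi$ of $K$ of weight one whose conductor divides $Np^n$ for some $n\geq0$.
\end{thm}

\begin{cor}\label{dens}
Order the fields $K$ satisfying {\rm (i)} by discriminant. Then the non-vanishing assertion of Theorem \ref{main} holds for a set of them of density one.
\end{cor}

\noindent The point is that one finite set of fields serves for all $n$. For any other $K\in\msk$, the $p$-adic $L$-function of Katz \cite{Ka}, \cite{HT} with tame conductor $N$ has no zero at a character of weight one in its range of interpolation. In particular, its restriction to the cyclotomic line, or to any other line, through such a character is non-zero.

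For a fixed imaginary quadratic field, there are classical non-vanishing theorems in towers due to Rohrlich \cite{Ro2}, \cite{Ro3} and Greenberg \cite{Gre}, all of which allow exceptional characters. When $g>1$, we know of no analogue of Rohrlich's cyclotomic theorem for a given $\psi$. The theorems of Hida \cite{Hi}, Hsieh \cite{Hs} and Burungale and Disegni \cite{BD} concern the generic member of an anticyclotomic family over a fixed field. For varying $K$, Masri and Yang \cite{MY}, Burungale and Hida \cite{BH}, Burungale and Tian \cite{BT}, and recently L. Yang \cite{Ya}, treat self-dual $L$-functions, and show that the number of class group twists with non-zero central value or derivative tends to infinity.

\medskip

When $F=\BQ$ and $N$ is even, condition (ii) is automatic, so that Theorem \ref{main} applies to all but finitely many imaginary quadratic fields in which $p$ splits. For characters unramified outside $p$, we have the following explicit result.

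\begin{thm}\label{expl}
Let $K$ be an imaginary quadratic field of class number $h$, in which $p$ splits. Assume that $12h\geq p(p+1)$, and that no prime ramifies in both $K$ and $\BQ(\mu_{p-1})$. Then $L(\psi,1)\neq0$ for every Hecke character $\psi$ of $K$ of weight one which is unramified outside $p$. In particular, if $p=2$ or $3$, this holds for every imaginary quadratic field in which $p$ splits.
\end{thm}

\begin{cor}\label{bsd}
Let $K$ and $p$ be as in Theorem \ref{expl}, and let $H$ be the Hilbert class field of $K$. Let $E/H$ be an elliptic curve with complex multiplication by $\CO_K$ and good reduction outside $p$, such that $H(E_{\rm tors})/K$ is abelian. Let $J\supset H$ be any finite abelian extension of $K$ unramified outside $p$. Then $L(E/J,1)\neq0$, the groups $E(J)$ and $\Sha(E/J)$ are finite, and the full Birch and Swinnerton-Dyer formula holds for $E/J$. In particular, $E$ has no point of infinite order over $H(E_{p^\infty})$.
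\end{cor}

\noindent The arithmetic assertions here are deduced from the non-vanishing by the theorem of Burungale and Flach \cite{BF}. The result of Coates and Li recalled above is the case $p=2$, $E=A^{(-\beta)}$, for one $\BZ_2$-extension inside the two variable tower.

For $q\equiv3\bmod8$, where $2$ is inert, Coates and Li conjectured that the value over $H$ is still non-zero. This is \cite[Conjecture 1.8]{CL}, where the superscript $-q$ is a misprint for $-\beta$. It was tested numerically in \cite{DJS}.

\begin{thm}\label{conj}
For every prime $q>3$ with $q\equiv3\bmod8$, we have $L(A^{(-\beta)}/H,1)\neq0$.
\end{thm}

\noindent We should point out the limits of these results. Our proof of Theorem \ref{main} is not effective, so that for $g>1$ it does not decide the question for a field given in advance. It says nothing about towers at primes which do not split. Also, a conjugate self-dual character of weight one is ramified wherever $K/F$ is, and so such characters, including that of $A$ itself, lie outside its scope.

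\medskip

The proof has three steps. In \S3, following an idea of Rohrlich \cite{Ro1} for imaginary quadratic fields, we show that a subgroup of bounded index of the unramified twists of $\psi$ consists of Galois conjugates of $\psi$. Hence one vanishing $L$-value forces a non-zero Eisenstein series of weight one to vanish at an individual CM point (\S4). The level of this series grows with $\psi$, so that infinitely many divisors arise. The main new step, in \S5, uses the fact that the CM points are canonical lifts to reduce to a single divisor. It is a version in families of a theorem of Monsky \cite{Mo} (see also \cite{Se}), and is related to the theorems of Tate--Voloch type in \cite{Bu}, \cite{Ha}, \cite{Qi}. In \S6 we conclude with the Andr\'e--Oort conjecture, proved by Tsimerman \cite{Ts}, whose use in non-vanishing problems is due to Burungale and Hida \cite{BH}. In \S7, where $F=\BQ$, the last two steps are replaced by a comparison of the class number with the number of zeros of a modular form, in the spirit of Rodriguez Villegas and Yang \cite{RY}.

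\section{Notation and preliminaries}

We regard $\ov\BQ$ as a subfield of $\BC$, and fix an embedding of it into $\BC_p$. Let $W$ be the ring of Witt vectors of $\Fb$. The letter $R$ denotes the ring of integers of a finite extension of the fraction field of $W$, which we enlarge as needed, and $\varpi$ is a uniformizer of $R$. Write $\CO$, $\fd$ and $h_F$ for the ring of integers, the different and the class number of $F$, and $\Nm$ for the norm from $F$ to $\BQ$. A subscript $p$ means tensor product with $\BZ_p$, and a hat means tensor product with $\wh\BZ$. A subscript $+$ means totally positive.

Let $\psi$ have weight one and type $\Phi$. We attach to it the locally constant character $\lambda$ of $\wh K^\times$ such that $\lambda(\alpha)=\alpha^{-\Phi}$ for $\alpha\in K^\times$, and $\lambda(t)=\psi((t))^{-1}$ for ideles $t$ which are trivial at the conductor. On $\wh F^\times$ we have $\lambda(z)=\omega(z)|z|$, where $\omega$ is the finite part of a totally odd idele class character of finite order.

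We shall use the following two theorems. The first is a consequence of Blasius' proof \cite{Bl} of Deligne's conjecture for Hecke characters of CM fields, and the second is a special case of a theorem of Kneser \cite{Kn}.

\begin{thm}\label{blasius}
If $L(\psi,1)=0$, then $L(\psi^\sigma,1)=0$ for all $\sigma\in\Gal(\ov\BQ/\BQ)$.
\end{thm}

\begin{thm}\label{kneser}
Let $k\subset\ov\BQ$ be a field, and $G\subset\ov\BQ^\times$ a group containing $k^\times$ with finite index. If every root of unity in $G$ lies in $k$, then $[k(G):k]=(G:k^\times)$.
\end{thm}

We next recall Hecke's Eisenstein series of weight one (see \cite[\S6]{DR}, \cite[Chapter III]{Ka}). A Schwartz function $\phi$ on $\wh F^2$ is invariant under some subgroup $U$ of finite index in $\CO_+^\times$. We write $\sum^*$ for a sum over non-zero $U$-orbits, divided by $(\CO_+^\times:U)$. For $\tau$ in the product $\BH^g$ of upper half planes, define by analytic continuation
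$$
E(\tau,\phi)=\sum\nolimits^*_{(m,n)\in F^2}\frac{\phi(m,n)}{\Nm(m\tau+n)\,|\Nm(m\tau+n)|^{2s}}\bigg|_{s=0}.
$$
This is a holomorphic Hilbert modular form of parallel weight one. Composing $\phi$ with an element of $\GL_2(F)$ of totally positive determinant replaces it by a non-zero multiple of a translate. Let $\mathbf e$ be the character of $\wh F$ with $\mathbf e(x)=\exp(2\pi i\Tr x)$ for $x\in F$, and put $\wt\phi(m,y)=\int_{\wh F}\phi(m,x)\mathbf e(xy)\,dx$, with the self-dual measure. Poisson summation in $n$ gives
\begin{equation}\label{four}
E(\tau,\phi)=a(\phi)+(-\pi i)^gb(\phi)+(-2\pi i)^g\sum\nolimits^*_{my\gg0}\sgn(\Nm m)\,\wt\phi(m,y)\,e^{2\pi i\Tr(my\tau)},
\end{equation}
where $u\in U$ sends $(m,y)$ to $(um,u^{-1}y)$, and
$$
a(\phi)=\sum\nolimits^*_{n\in F}\frac{\phi(0,n)}{\Nm n\,|\Nm n|^{2s}}\bigg|_{s=0},\qquad
b(\phi)=\sum\nolimits^*_{m\in F}\frac{\sgn(\Nm m)\,\wt\phi(m,0)}{|\Nm m|^{2s}}\bigg|_{s=0}.
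$$

Finally, we recall some facts on $p$-adic modular forms (\cite[\S\S4, 5]{DR}, \cite[Chapter I]{Ka}), valid for every $p$. Fix representatives $\fc$, prime to $p$, of the narrow ideal classes of $F$, and an integer $M\geq4$ prime to $p$. Given $\fc$, put $\Lambda=\fc^{-1}\oplus\fd^{-1}$ and $A_\tau=\BC^g/(\fc^{-1}\tau+\fd^{-1})$. Let $\Gamma_n$ be the subgroup of $\SL(\Lambda)$ which acts trivially on $\Lambda/M\Lambda$ and on the image of $0\oplus\fd^{-1}$ in $\Lambda/p^n\Lambda$. Then $\Gamma_n\backslash\BH^g$ is the set of complex points of the moduli scheme $\CX_n$ of $\fc$-polarized Hilbert--Blumenthal abelian varieties with a symplectic level $M$ structure and an embedding of $\fd^{-1}\otimes\mu_{p^n}$. Consider these schemes over $W$, and let $X$ be the ordinary locus in the special fibre of $\CX_0$. The special fibres for $n\geq1$ form the Igusa tower $\Ig\to X$, which is pro-\'etale with group $\CO_p^\times$, and is irreducible. (The references use a $\mu_M$-level structure. Our tower is a quotient of the one with $\mu_{M^2}$-level structure, so this makes no difference.)

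Let $V_R$ be the ring of functions on the formal Igusa tower over $R$. The $q$-expansion principle asserts that a form on $\Gamma_n$ with Fourier coefficients in $R\cap\ov\BQ$ defines an element of $V_R$, and that an element of $V_R$ is divisible by $\varpi^a$ if its $q$-expansion is. This element vanishes at a $W$-point of the tower exactly when the form vanishes at the underlying point of $\CX_n$. If $B$ is a perfect $\Fb$-algebra, every point of $\Ig(B)$ has a Serre--Tate canonical lift to $W(B)$. Evaluation there gives a homomorphism
\begin{equation}\label{can}
V_R\longrightarrow W(B)\otimes_WR,
\end{equation}
which is functorial in $B$.

\section{Galois conjugates of the character $\psi$}

We now begin the proof of Theorem \ref{main}. We may assume that $N$ is prime to $p$. Choose the integer $M$ above to be a multiple of $N$, such that the primes of $F$ dividing $M$ generate the class group of $F$, and such that $Mp$ is divisible by every prime factor of
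$$
6h_FD_F\prod_{\fl\mid Np}\bigl((\Nm\fl)^2-1\bigr).
$$
Let $\mu$ be the group of roots of unity of order dividing a power of $Mp$. Let $\msk'$ be the set of $K\in\msk$ in which some prime not dividing $Mp$ ramifies. By Hermite's theorem, it contains all but finitely many members of $\msk$.

In this section $K\in\msk'$, and $\psi$ has weight one, type $\Phi$, and conductor dividing $Np^\infty$. By the choice of $M$, we have $\lambda(\wh\CO_K^\times)\subset\mu$. We embed $K$ in $\ov\BQ$ by one of the elements of $\Phi$, and let $k$ be the field obtained by adjoining $\mu$ to the Galois closure of $K$.

\begin{lem}\label{inertia}
There is an element $s\in\Gal(k/\BQ)$ which fixes $\mu$, interchanges the identity embedding of $K$ with its complex conjugate, and fixes all other embeddings of $K$. If $\fL\nmid Mp$ is a prime of $K$ ramified over $F$, then $s$ generates the inertia group of every prime of $k$ above $\fL$. All CM types of $K$ are Galois conjugate, and $\mu$ is the group of all roots of unity in $k$.
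\end{lem}

\begin{proof}
Such a prime $\fL$ exists, since $K\in\msk'$. Let $\ell$ be the rational prime below it. As $\ell$ divides $D_K$ exactly once, $\fL$ is the only ramified prime of $K$ above $\ell$, and it has ramification index $2$ and degree $1$. Hence the inertia group of a prime of $k$ above $\fL$ has one orbit of length two on the embeddings of $K$, namely that of the identity, and fixes all the others. It acts trivially on $\mu$ and on the embeddings of $F$, because $\ell\nmid MpD_F$. This gives the first two assertions. The conjugates of $s$ interchange each of the $g$ pairs of complex conjugate embeddings separately, which gives the third. Finally, a prime $\ell\nmid Mp$ has ramification index at most $2<\ell-1$ in $k$, so that $\mu_\ell\not\subset k$.
\end{proof}

Let $Y$ be the subgroup of the class group $\Cl(K)$ generated by the ideals of $F$ and by the primes dividing $M$ which are ramified over $F$.

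\begin{lem}\label{kummer}
Let $\fa$ be an ideal of $K$ prime to $Mp$. If the class of $\fa$ lies in $Y$, then $\psi(\fa)\in k$. Conversely, if $\psi(\fa)$ is the product of an element of $k$ and any root of unity, then the class of $\fa$ lies in $Y$.
\end{lem}

\begin{proof}
The values of $\lambda$ on $K^\times\wh\CO_K^\times$ lie in $k$. Let $y$ be an idele of $F$, or a uniformizer at a ramified prime dividing $M$. Then $y^{2h_F}\in F^\times\wh\CO_K^\times$, so that $\lambda(y)\in\mu\,|\lambda(y)|$. Moreover $|\lambda(y)|$ is rational in the first case, and is a power of $\sqrt\ell\in\BQ(\mu)$, with $\ell\mid M$, in the second. This proves the first assertion.

For the converse, we may change $\fa$ within its class so that it is prime to $D_K$. Write $\psi(\fa)=\zeta y$ with $y\in k$. For a suitable $n\geq1$ we have $\fa^n=(\alpha)$ and $y^n=\alpha^\Phi$. Put $z=y/s(y)$, so that
$$
z^n=\alpha/\ov\alpha,\qquad z\,s(z)=1.
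$$
Let $\fL\nmid Mp$ be ramified over $F$. At each prime $w$ of $k$ above $\fL$, the element $y$ is a unit and $s$ lies in the inertia group, whence
\begin{equation}\label{cong}
z\equiv1\bmod w.
\end{equation}
We claim that $z\in K$. Take $\sigma\in\Gal(k/K)$. It commutes with $s$, and $\xi=\sigma(z)/z$ is a root of unity in $k$. Thus $s(\xi)=\xi$ by Lemma \ref{inertia}, while $\xi\,s(\xi)=1$. So $\xi=\pm1$. But $\sigma$ permutes the primes $w$ above $\fL$, and these have odd residue characteristic, so \eqref{cong} forces $\xi=1$. This proves the claim.

By Hilbert's Theorem 90, $z=\gamma/\ov\gamma$ with $\gamma\in K^\times$. Since $(z)=\fa/\ov\fa$, the ideal $\gamma^{-1}\fa$ equals its complex conjugate. It is therefore the product of an ideal of $F$ and distinct primes ramified over $F$, none of which divides $p$, by (i). For $\fL$ as above, $\gamma/\ov\gamma$ is congruent to $(-1)^{\ord_\fL\gamma}$ modulo $\fL$. Thus $\ord_\fL\gamma$ is even by \eqref{cong}, and $\fL$ is not one of these primes. Hence the class of $\fa$ lies in $Y$.
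\end{proof}

\begin{prop}\label{twists}
If $L(\psi,1)=0$, then $L(\psi\chi,1)=0$ for every character $\chi$ of $\Cl(K)/Y$.
\end{prop}

\begin{proof}
Let $G$ be generated by $k^\times$ and the values of $\psi$ on ideals prime to $Mp$. By Lemma \ref{kummer}, $G/k^\times\simeq\Cl(K)/Y$, and all roots of unity in $G$ lie in $k$. By Theorem \ref{kneser}, $\psi$ has $(\Cl(K):Y)$ distinct conjugates $\psi^\sigma$ over $k$. Each quotient $\psi^\sigma/\psi$ is a character of $\Cl(K)/Y$, so all such characters occur. Now apply Theorem \ref{blasius}.
\end{proof}

\section{Eisenstein series attached to the character $\psi$}

The first two lemmas of this section hold for any $K$, and any $\psi$ of weight one and type $\Phi$. An $F$-linear isomorphism $j:F^2\to K$ has the form $j(m,n)=w(m\tau+n)$. We call it \emph{positive} if $\tau_j=(\sigma(\tau))_{\sigma\in\Phi}$ lies in $\BH^g$. For a Schwartz function $\phi$ on $\wh K$ and a positive $j$, put
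\begin{equation}\label{value}
e(\phi)=\sum\nolimits^*_{\alpha\in K}\frac{\phi(\alpha)}{\alpha^\Phi|\alpha^\Phi|^{2s}}\bigg|_{s=0}=w^{-\Phi}E(\tau_j,\phi\circ j).
\end{equation}
We say that $\phi$ is \emph{null} if $E(\tau,\phi\circ j)$ vanishes identically in $\tau$. This does not depend on the positive $j$. For $t\in\wh K^\times$, write $\phi_t(\alpha)=\phi(t\alpha)$.

\begin{lem}\label{hecke}
Assume that $\phi_u=\lambda(u)^{-1}\phi$ for all $u\in\wh\CO_K^\times$. Then $P(t)=\lambda(t)e(\phi_t)$ depends only on the ideal class of $t$. If $Y$ is a subgroup of $\Cl(K)$ such that $L(\psi\chi,1)=0$ for all characters $\chi$ of $\Cl(K)/Y$, then $\sum_{y\in Y}P(ty)=0$ for all $t$.
\end{lem}

\begin{proof}
The first assertion holds because $e(\phi_{\gamma t})=\gamma^\Phi e(\phi_t)$ for $\gamma\in K^\times$. On breaking up the Tate integral
$$
\int_{\wh K^\times}\phi(t)\lambda(t)\chi(t)|t|^s\,d^\times t
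$$
into ideal classes, we see that its value at $s=0$ is a non-zero multiple of $\sum_{t\in\Cl(K)}\chi(t)P(t)$. This integral is the product of $L(\ov\psi\chi,1+s)$ and an entire function, and $L(\ov\psi\chi,1)$ is the complex conjugate of $L(\psi\ov\chi,1)$. The lemma follows from the orthogonality of characters.
\end{proof}

A linear combination of Eisenstein series of weight one may well vanish identically. The next lemma allows us to avoid this. Define
$$
I(\phi,t)=\int_{\wh F^\times}\phi(zt)\lambda(z)|z|^{2s}\,d^\times z\,\bigg|_{s=0}.
$$

\begin{lem}\label{null}
Assume that, at some prime $\fl$ of $F$ which ramifies in $K$, the function $\phi$ has the characteristic function of $\CO_{K,\fl}$ as a tensor factor. If $\phi_t$ is null for every $t\in\wh K^\times$, then $I(\phi,t)=0$ for every $t$.
\end{lem}

\begin{proof}
Let $G$ be the general linear group of the $F$-vector space $K$, and let $\mathcal U$ be the stabilizer of $\phi$ in $G(\wh F)$. Whether $\phi\circ x$ is null depends only on the double coset $\mathcal UxG(F)_+$ of $x\in G(\wh F)$, where $G(F)_+$ is the subgroup with totally positive determinant. By strong approximation, the determinant identifies these double cosets with $\wh F^\times/F_+^\times\det\mathcal U$. Now $\det\mathcal U$ contains $\CO_\fl^\times$. Since $\fl$ ramifies, class field theory shows that $\wh F^\times$ is generated by $F^\times_+$, $\CO_\fl^\times$ and the norms from $\wh K^\times$. Thus every double coset meets $\wh K^\times$, and $\phi\circ x$ is null for all $x$.

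Take a positive $j$ with $j(0,n)=n$, and put $\phi'=\phi\circ x\circ j$. By \eqref{four}, we have $a(\phi')+(-\pi i)^gb(\phi')=0$. The same holds for the function $\phi'(fm,n)$, where $f\in F$ has negative norm. This substitution preserves $a$ and changes the sign of $b$, so $a(\phi')=0$. But $I(\phi,t)$ is a finite linear combination of the numbers $a(\phi_{zt}\circ j)$, with $z$ running over representatives of a ray class group of $F$.
\end{proof}

We return to the setting of \S3, and choose our Schwartz function. For a locally constant function $\eta$ on $\CO_p^\times\times\CO_p^\times$, extended by zero to $F_p^2$, let $\theta_\eta$ be the Schwartz function on $F_p^2$ with $\wt{\theta_\eta}=\eta$. It is supported on $\CO_p^\times\times F_p$, and is invariant under translation by $0\oplus\fd_p^{-1}$. Hence it is fixed by $\Gamma_n$ for large $n$. If $\eta$ is a character, then
\begin{equation}\label{eigen}
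\theta_\eta(um,vx)=\eta(u,v^{-1})\theta_\eta(m,x)\qquad(u,v\in\CO_p^\times).
\end{equation}

Suppose that $L(\psi,1)=0$. By Theorem \ref{blasius}, Lemma \ref{inertia} and (i), we may replace $\psi$ by a conjugate so that $\Phi$ is $p$-ordinary. This means that the product $\fP$ of the primes above $p$ induced by $\Phi$ is prime to $\ov\fP$. Thus $K_p=K_{\ov\fP}\times K_\fP$, and each factor is $F_p$. Fix a generator $\delta$ of $\fd_p$, and define
$$
\iota:K_p\to F_p^2,\qquad\iota(\alpha)=(\alpha_{\ov\fP},\,\delta^{-1}\alpha_\fP).
$$
It maps $\CO_{K,p}$ onto $\Lambda_p$. Let $\eta$ be the character with $\eta(u,v^{-1})=\lambda(u,v)^{-1}$ for $(u,v)\in\CO_{K,\ov\fP}^\times\times\CO_{K,\fP}^\times$. We take $\phi$ to be the product of the following local functions. At $p$ it is $\theta_\eta\circ\iota$. At a prime dividing $M$ it is $\lambda^{-1}$ on the units and zero elsewhere. At all other primes it is the characteristic function of the integers. By \eqref{eigen}, $\phi$ satisfies the hypothesis of Lemma \ref{hecke}.

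Fix ideles $z$ of $F$ representing its ideal classes, supported at the primes dividing $M$, and with $z^{-1}$ integral. Let $\msy$ be the family of all products
$$
y=z\prod_{\fL\in S}\pi_\fL^{-1},
$$
where $S$ runs over the sets of primes of $K$ dividing $M$ and ramified over $F$, and $\pi_\fL$ is a uniformizer at $\fL$. This family has bounded size, and represents each class of $Y$ equally often. Put
$$
\phi^\natural=\sum_{y\in\msy}\lambda(y)\phi_y.
$$

\begin{lem}\label{natural}
We have $e(\phi^\natural_t)=0$ for all $t\in\wh K^\times$. There is a $t$, with $t_p=1$, for which $\phi^\natural_t$ is not null.
\end{lem}

\begin{proof}
The first assertion follows from Proposition \ref{twists} and Lemma \ref{hecke}. For the second, take an idele $t'$ which is $1$ away from $p$ and has $\theta_\eta(\iota(t'_p))\neq0$. The terms with $S\neq\emptyset$ contribute nothing to $I(\phi^\natural,t')$, because an idele of $F$ has even order at a ramified prime. Each of the other terms contributes $I(\phi,t')$. At the primes dividing $Mp$, the integrand defining $I(\phi,t')$ is supported on the units, and is a non-zero constant there. Hence $I(\phi^\natural,t')$ is a non-zero multiple of $L(\omega,1)$, and so is not zero. As $K\in\msk'$, Lemma \ref{null} applies, and some $\phi^\natural_t$ is not null. This property is unchanged on multiplying $t$ by an element of $K^\times\wh\CO_K^\times$, so we may arrange that $t_p=1$.
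\end{proof}

We now replace $M$ by a fixed power of itself, which changes neither $\mu$ nor $Y$. We may then assume that, away from $p$, each $\phi_y$ is supported on $\wh\CO_K$ and is periodic modulo $M$. Let $\CG$ be the quotient of $\CO_p^\times\times\CO_p^\times$ by the closure of the group of pairs $(u,u^{-1})$, where $u\in\CO_+^\times$ and $u\equiv1\bmod M$. Our character $\eta$ factors through $\CG$. A function on $\Lambda/M\Lambda$ will be viewed as a Schwartz function away from $p$, supported on $\wh\Lambda$.

\begin{prop}\label{reduce}
There is a finite set of tuples $(\fc;f_1,\dots,f_r)$, depending only on $F$, $p$ and $N$, where the $f_\nu$ are functions $\Lambda/M\Lambda\to\ov\BQ$, with the following property. Suppose that $K\in\msk'$ has a character $\psi$ of weight one and conductor dividing $Np^\infty$ with $L(\psi,1)=0$. Then there exist one of these tuples, a character $\eta$ of $\CG$ of finite order, roots of unity $\zeta_1,\dots,\zeta_r$ of $p$-power order, and a point $x\in X(\Fb)$, such that
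\begin{itemize}
\item[(a)] the canonical lift of $x$ has complex multiplication by $K$;
\item[(b)] the form $\sum_\nu\zeta_\nu E(\tau,f_\nu\otimes\theta_\eta)$ is not identically zero;
\item[(c)] this form vanishes at the canonical lift of every point of $\Ig$ above $x$.
\end{itemize}
\end{prop}

\begin{proof}
Take $t$ as in Lemma \ref{natural}, and put $\fa=K\cap t^{-1}\wh\CO_K$. For one of our ideals $\fc$, there is a positive $j$ with $j(\Lambda)=\fa$. Since $\SL(\Lambda)$ is dense in $\SL(\Lambda_p)$, we may choose $j$ so that $\iota\circ j$ is as close as we please to a diagonal element of $\GL(\Lambda_p)$. Then $\theta_\eta\circ\iota\circ j$ is a non-zero multiple of $\theta_\eta$, by \eqref{eigen}.

Away from $p$, each $\phi_{yt}\circ j$ is a function on $\Lambda/M\Lambda$ whose non-zero values are roots of unity of bounded order. The numbers $|\lambda(y)|$ lie in a fixed finite set. Since $y^{2h_F}\in F^\times\wh\CO_K^\times$, the quotient $\lambda(y)/|\lambda(y)|$ is a root of unity whose order has bounded prime to $p$ part. Thus $\phi^\natural_t\circ j$ is a non-zero multiple of $\sum_\nu\zeta_\nu f_\nu\otimes\theta_\eta$, with only finitely many possibilities for the tuple. This proves (b). Also, by \eqref{value} and Lemma \ref{natural}, the form vanishes at $\tau_j$.

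Now $A_{\tau_j}\simeq\BC^\Phi/\Phi(\fa)$ has complex multiplication by $\CO_K$. It is defined over $\ov\BQ$, and has potentially good reduction. Since $\Phi$ is $p$-ordinary, its $p$-divisible group is the product of the $\fP$-part, which is of multiplicative type, and the $\ov\fP$-part, which is \'etale. It is therefore the canonical lift of its reduction $x\in X(\Fb)$. Let $n$ be such that $\Gamma_n$ fixes $\theta_\eta$. By our choice of $j$, the standard embedding of $\fd^{-1}\otimes\mu_{p^n}$ into $A_{\tau_j}$ has as its image the $\fP$-part of the $p^n$-torsion. So $\tau_j$ gives the image in $\CX_n$ of the canonical lift of a point of $\Ig$ above $x$. By \eqref{eigen}, the form is an eigenvector for the group $\CO_p^\times$, which permutes these points transitively. This proves (c).
\end{proof}

\section{Zeros of Iwasawa functions at canonical lifts}

The aim of this section is to remove the dependence of the form in Proposition \ref{reduce} on $\psi$. Throughout, $\Gamma$ is the product of a finite abelian group and $\BZ_p^d$, and $v$ is the valuation of $\BC_p$ with $v(p)=1$.

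\begin{lem}\label{flag}
Let $(\xi_i)$ be a sequence of characters of finite order of $\BZ_p^d$, with $d\geq1$. After passing to a subsequence, there is a basis $\gamma_1,\dots,\gamma_d$ of $\BZ_p^d$ such that either
\begin{itemize}
\item[(a)] $\xi_i(\gamma_d)$ is independent of $i$, or
\item[(b)] the orders $p^{n_{i,l}}$ of the $\xi_i(\gamma_l)$ satisfy $n_{i,d}\to\infty$, and $n_{i,l}-n_{i,l+1}\to\infty$ for $1\leq l<d$.
\end{itemize}
\end{lem}

\begin{proof}
Let $p^{n_i}$ be the order of $\xi_i$. If the $n_i$ are bounded, then $\xi_i$ is constant along a subsequence, and (a) holds. So assume that $n_i\to\infty$. Write $\xi_i(\gamma)=\zeta_i^{u_i(\gamma)}$, where $\zeta_i$ has order $p^{n_i}$ and $u_i:\BZ_p^d\to\BZ_p$ is linear and surjective. By compactness, we may assume that the $u_i$ converge to a surjective linear form $u$. Choose $\gamma_1$ with $u(\gamma_1)=1$. Then $\xi_i(\gamma_1)$ has order $p^{n_i}$ for large $i$, while the restriction of $\xi_i$ to $\ker u$ has order $p^{n_i'}$ with $n_i-n_i'\to\infty$. If $d=1$, we have (b). Otherwise we apply induction to $\ker u$.
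\end{proof}

Let $B$ be a perfect integral domain over $\Fb$. We call a sequence of $\Fb$-algebra homomorphisms $x_i:B\to\Fb$ \emph{generic} if each non-zero $b\in B$ has $x_i(b)\neq0$ for all but finitely many $i$. Put $B_R=W(B)\otimes_WR$. This ring has no $\varpi$-torsion, is $\varpi$-adically separated, and satisfies $B_R/\varpi=B$. Each $x_i$ induces a map $B_R\to R$. For $\CE\in B_R[[\Gamma]]$ and a character $\xi$ of finite order, we write $\CE(x_i,\xi)$ for the image of $\CE(\xi)$ under this map.

\begin{prop}\label{monsky}
Let $(x_i)$ be generic, and let $\CE\in B_R[[\Gamma]]$. Suppose that $\CE(x_i,\xi_i)=0$ for all $i$, where the $\xi_i$ are characters of $\Gamma$ of finite order. Then $\CE(\xi_i)=0$ for infinitely many $i$.
\end{prop}

\begin{proof}
Passing to a subsequence, we may assume that the $\xi_i$ agree on the finite factor of $\Gamma$. After specializing at this common restriction, we may take $\Gamma=\BZ_p^d$, and we argue by induction on $d$. If $\CE=0$ there is nothing to prove. Otherwise we divide by a power of $\varpi$, so that $\CE$ is non-zero modulo $\varpi$. When $d=0$, this contradicts the genericity of $(x_i)$. When $d\geq1$, apply Lemma \ref{flag}. In case (a), we specialize $\gamma_d$ to the common value $\xi_i(\gamma_d)$ and use the inductive hypothesis.

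We show that case (b) is impossible. Put $T_l=\gamma_l-1$ and $v_{i,l}=v(\xi_i(\gamma_l)-1)$. Since a primitive $p^n$-th root of unity $\zeta$ has $v(\zeta-1)=1/(p^{n-1}(p-1))$, we have
\begin{equation}\label{scales}
v_{i,d}\to0,\qquad v_{i,l}/v_{i,l+1}\to0\quad(1\leq l<d).
\end{equation}
Write $\CE=\sum_e c_eT_1^{e_1}\cdots T_d^{e_d}$, and order the exponents lexicographically by $(e_d,\dots,e_1)$. Let $e$ be the least exponent with $c_e\not\equiv0\bmod\varpi$. By genericity, $x_i(c_e)$ is a unit for large $i$. The corresponding term of $\CE(x_i,\xi_i)$ then has valuation exactly $w_i=\sum_le_lv_{i,l}$.

The terms with smaller exponent have valuation at least $v(\varpi)$, which exceeds $w_i$ for large $i$. Let $e'>e$, and let $l$ be the largest index with $e'_l\neq e_l$. Then $e'_l\geq e_l+1$, so the term with exponent $e'$ has valuation at least
$$
w_i+v_{i,l}-\sum_{m<l}e_mv_{i,m}.
$$
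By \eqref{scales}, this also exceeds $w_i$ for large $i$, uniformly in $e'$. Hence $\CE(x_i,\xi_i)\neq0$ for large $i$, which is a contradiction.
\end{proof}

\begin{thm}\label{single}
Let $\CE\in V_R[[\Gamma]]$. For each $i\geq1$, let $x_i\in X(\Fb)$, and let $\xi_i$ be a character of $\Gamma$ of finite order such that $\CE(\xi_i)$ vanishes at the canonical lifts of all points of $\Ig$ above $x_i$. Then there is a single index $i_0$ such that, for infinitely many $i$, the function $\CE(\xi_{i_0})$ vanishes at the canonical lift of a point above $x_i$.
\end{thm}

\begin{proof}
Since $X$ is Noetherian, there is a closed subset $Z$ which is minimal among those containing $x_i$ for infinitely many $i$. It is irreducible, and we give it the reduced structure. Replace $Z$ by a non-empty affine open subset, and keep only those $i$ with $x_i\in Z$. A non-zero function on $Z$ then vanishes at $x_i$ for only finitely many $i$.

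The inverse image of $Z$ in $\Ig$ is affine, and its coordinate ring is an integral extension of $\CO(Z)$. Divide this ring by a prime ideal lying over zero, and let $B$ be the perfection of the quotient. Thus $B$ is a perfect domain, integral over $\CO(Z)$, and we have a point of $\Ig(B)$. Each $x_i$ extends to a homomorphism $\wt x_i:B\to\Fb$. Every non-zero element of $B$ divides a non-zero element of $\CO(Z)$, so that $(\wt x_i)$ is generic.

Apply Proposition \ref{monsky} to the image of $\CE$ under \eqref{can}. We find an index $i_0$ for which $\CE(\xi_{i_0})$ has image zero in $B_R$. By the functoriality of \eqref{can}, it vanishes at the canonical lift of every $\wt x_i$.
\end{proof}

\section{Proof of the main theorem}

\begin{lem}\label{ao}
Any infinite set of points of $\Gamma_n\backslash\BH^g$, each with complex multiplication by a field in $\msk'$, is Zariski dense.
\end{lem}

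\begin{proof}
Tsimerman's theorem \cite{Ts} asserts that the Zariski closure of a set of CM points in a Siegel modular variety is a finite union of special subvarieties, and this implies the same for Hilbert modular varieties. It therefore suffices to show that a special subvariety through a point with complex multiplication by $K\in\msk'$ is either that point or the whole variety.

Such a subvariety is the image of the orbit of the point under $G'(\BR)^+$, where $G'$ is a $\BQ$-subgroup of $\mathrm{Res}_{F/\BQ}\GL_2$ containing the Mumford--Tate group of the point. All $2^g$ CM types of $K$ are conjugate, by Lemma \ref{inertia}. Hence this Mumford--Tate group contains the torus $T$ of elements of $K$ of norm one to $F$. Write $\mathrm{End}_F(K)=K\oplus Kc$, where $c$ is complex conjugation. An element $t\in T(\BQ)$ acts by conjugation trivially on $K$, and as multiplication by $t^2$ on $Kc$. These elements $t^2$ generate the field $K$, since they are Zariski dense in $T$ and the $2g$ embeddings of $K$ give distinct characters of $T$. Thus $Kc$ is irreducible over $\BQ$, and the Lie algebra of $G'$ either lies in $K$ or contains $Kc$. As $Kc\otimes\BR$ is the tangent space of $\BH^g$ at the point, the lemma follows.
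\end{proof}

We can now prove Theorem \ref{main}. Suppose that there are infinitely many distinct fields $K_i\in\msk'$, each having a character of weight one and conductor dividing $Np^\infty$ with vanishing central value. Apply Proposition \ref{reduce} to each of them. Passing to a subsequence, we may assume that the tuple $(\fc;f_1,\dots,f_r)$ is always the same. Write $\eta_i$, $\zeta_{i,\nu}$ and $x_i$ for the remaining data.

Let $\eta$ be any locally constant function on $\CG$. Both constant terms in \eqref{four} vanish for $f_\nu\otimes\theta_\eta$, and so
\begin{equation}\label{qexp}
E(\tau,f_\nu\otimes\theta_\eta)=(-2\pi i)^g\sum\nolimits^*_{my\gg0}\sgn(\Nm m)\,\wt f_\nu(m,y)\,\eta(m,y)\,e^{2\pi i\Tr(my\tau)}.
\end{equation}
The $\wt f_\nu$ take finitely many values, all algebraic. Hence there is a constant $C\neq0$ such that $CE(\tau,f_\nu\otimes\theta_\eta)$ has $p$-integral algebraic Fourier coefficients whenever $\eta$ has $p$-integral algebraic values. By the $q$-expansion principle, these forms define measures $\CE_\nu\in V_R[[\CG]]$. They are the Eisenstein measures of \cite{Ka}, \cite{HT}. Put $\Gamma=\CG\times\BZ_p^r$, let $\gamma_1,\dots,\gamma_r$ be the standard basis of the second factor, and define
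$$
\CE=\sum_{\nu=1}^r\CE_\nu\,[\gamma_\nu]\in V_R[[\Gamma]].
$$
Let $\xi_i$ be the character of $\Gamma$ which equals $\eta_i$ on $\CG$ and sends $\gamma_\nu$ to $\zeta_{i,\nu}$. Then $\CE(\xi_i)$ is $C$ times the form attached to $K_i$ by Proposition \ref{reduce}.

By (c) of that proposition, Theorem \ref{single} applies. Thus one form $\CE(\xi_{i_0})$, on one group $\Gamma_n$, vanishes at points with complex multiplication by $K_i$ for infinitely many $i$. By Lemma \ref{ao} it vanishes identically, contrary to (b). This completes the proof of Theorem \ref{main}.

\medskip

We deduce Corollary \ref{dens}. The number of $K$ satisfying (i) with $|D_K|\leq x$ is asymptotic to a positive multiple of $x$, by \cite{DW}. Each ideal of $F$ is the relative discriminant of a bounded number of quadratic extensions. If $\ell\nmid D_F$ and $\ell^2\mid D_K$, then the relative discriminant is divisible by one of a bounded number of ideals of norm at least $\ell^2$ which depend only on $\ell$. Hence, for $b$ large, the number of $K$ with $|D_K|\leq x$ and with $\ell^2\mid D_K$ for some $\ell>b$ is $O(x/b)$. All the other fields satisfying (i) belong to $\msk(F,p,N\cdot b!)$, and so only finitely many of them are exceptional. It remains to let $b\to\infty$.

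\section{Imaginary quadratic fields}

From now on $F=\BQ$. Proposition \ref{twists} then has the following sharper form (compare \cite{Ro1}).

\begin{lem}\label{quad}
Let $K\neq\BQ(i),\BQ(\sqrt{-3})$, and let $\psi$ have weight one. Let $k_0$ be the cyclotomic field generated by $\lambda(\wh\CO_K^\times)$, and assume that no prime ramifies in both $K$ and $k_0$. If $L(\psi,1)=0$, then $L(\psi\chi,1)=0$ for every character $\chi$ of $\Cl(K)$.
\end{lem}

\begin{proof}
Put $k=Kk_0$. The inertia group of a prime dividing $D_K$ is $\Gal(k/k_0)$, and those of the other primes generate $\Gal(k/K)$. Thus a root of unity in $k$ of $\ell$-power order lies in $k_0$ if $\ell\nmid D_K$, and in $K$ if $\ell\mid D_K$. So all roots of unity in $k$ lie in $k_0$.

The values of $\psi$ on principal ideals lie in $k$. Suppose that $\psi(\fa)$ is a root of unity times an element $y$ of $k$. A power of $y$ lies in $K$, so that $\sigma\mapsto\sigma(y)/y$ is a cocycle on $\Gal(k/K)=\Gal(k_0/\BQ)$ with values in $k_0^\times$. By Hilbert's Theorem 90, $y=\gamma b$ with $\gamma\in K$ and $b\in k_0$. The ideal $\gamma^{-1}\fa$ generates $b\CO_k$. It therefore equals its complex conjugate, and has even order at each ramified prime of $K$. Hence it is generated by a rational number, and $\fa$ is principal. We conclude as in the proof of Proposition \ref{twists}, with $Y$ trivial.
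\end{proof}

We now prove Theorem \ref{expl}. Its hypotheses exclude $\BQ(i)$ and $\BQ(\sqrt{-3})$, and we have $k_0\subset\BQ(\mu_{(p-1)p^\infty})$, so Lemma \ref{quad} applies. Suppose that $L(\psi,1)=0$. Take $\phi$ to be $\theta_\eta\circ\iota$ at $p$, as in \S4, and the characteristic function of the integers at all other primes. By Lemma \ref{hecke}, $e(\phi_t)=0$ for every $t$. Since $\eta(-1,-1)=\lambda(-1)=-1$, formula \eqref{qexp} shows that the corresponding Eisenstein series is a non-zero multiple of
$$
G=\sum_{\substack{m,y\geq1\\ p\nmid my}}\eta(m,y)\,Q^{my},\qquad Q=e^{2\pi i\tau}.
$$
Exactly as in the proof of Proposition \ref{reduce}, $G$ vanishes at the points of the formal Igusa tower above each of the $h$ elliptic curves with complex multiplication by $\CO_K$. These curves are canonical lifts, so their reductions have distinct $j$-invariants. The reduction $\ov G$ of $G$ modulo $\varpi$ thus vanishes above $h$ ordinary $j$-invariants. Now $\eta(m,y)\equiv m^ay^b\bmod\varpi$ for some integers $a,b$, with $a+b$ odd if $p$ is odd.

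If $p=2$ or $3$, it follows that $\ov G=\sum_{p\nmid n}\sigma_1(n)Q^n$. The $n$-th coefficient of the discriminant form $\Delta$ is congruent to $n\sigma_1(n)$ modulo $6$, and $3\mid\sigma_1(n)$ when $n\equiv2\bmod3$. So $\ov G$ is the reduction of $\Delta$, by the $q$-expansion principle. But $\Delta$ vanishes at no elliptic curve, which is a contradiction.

Assume that $p\geq5$. Since $\ov G$ is symmetric in $a$ and $b$, we may suppose that $b-a\not\equiv-1\bmod(p-1)$, and that $1\leq a\leq p-1$. Choose an even integer $w$ with $4\leq w\leq p+1$ and $w-1\equiv b-a\bmod(p-1)$. Then $p-1\nmid w$, so the Eisenstein series $G_w=-B_w/2w+\sum_n\sigma_{w-1}(n)Q^n$ is $p$-integral, and
$$
\ov G=(Q\,d/dQ)^aG_w\bmod p.
$$
The operator $Q\,d/dQ$ raises the weight of a modular form modulo $p$ by $p+1$. Hence $\ov G$ is a non-zero cusp form modulo $p$ of level one and weight at most $p(p+1)$. Our $h$ ordinary curves have endomorphism algebra $K$, so none has $j$-invariant $0$ or $1728$. The valence formula now gives $h+1\leq p(p+1)/12$, contrary to our hypothesis. This proves Theorem \ref{expl}.

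\medskip

For Corollary \ref{bsd}, recall that, since $H(E_{\rm tors})/K$ is abelian, the Hecke character of $E/H$ is $\psi\circ N_{H/K}$ for a character $\psi$ of $K$ of weight one \cite[Theorem 7.44]{Sh}. As $H/K$ is unramified, $\psi$ is unramified outside $p$. The value $L(E/J,1)$ is the product of the $|L(\psi\nu,1)|^2$ over the characters $\nu$ of $\Gal(J/K)$, and so is non-zero. Now \cite[Corollary 1]{BF} asserts that, for an elliptic curve over $J$ with complex multiplication by $\CO_K$, with $J(E_{\rm tors})/K$ abelian, and with non-zero central value, the groups $E(J)$ and $\Sha(E/J)$ are finite and the Birch and Swinnerton-Dyer formula holds. The last assertion follows because $H(E_{p^\infty})$ is a union of such fields $J$.

\medskip

Finally, we turn to the case in which $2$ is inert.

\begin{prop}\label{inert}
Let $K\neq\BQ(\sqrt{-3})$ be an imaginary quadratic field in which $2$ is inert. Let $\psi$ be a Hecke character of $K$ of weight one and conductor dividing $4$, with $\psi((\alpha))=\pm\alpha$ for all $\alpha$ prime to $2$. Then $L(\psi,1)\neq0$.
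\end{prop}

\begin{proof}
Suppose that $L(\psi,1)=0$. Let $\phi$ be $\lambda^{-1}$ on the units at $2$, extended by zero, times the characteristic function of the integers at all other primes. Lemma \ref{quad} applies with $k_0=\BQ$, so $e(\phi_t)=0$ for all $t$, by Lemma \ref{hecke}. On the other hand, $I(\phi,1)$ is a non-zero multiple of $L(\omega,1)$, so by Lemma \ref{null} some $\phi_t$ is not null. Put $\fa=K\cap t^{-1}\wh\CO_K$, and choose a positive $j$ with $j(\BZ^2)=\fa$. Then $G(\tau)=E(\tau,\phi_t\circ j)$ is a non-zero form of weight one which vanishes at $\tau_j$.

Now $\phi_t\circ j$ is a function on $(\BZ/4\BZ)^2$. The elements of norm one in $(\CO_K/4\CO_K)^\times$ form a group of order $6$. Through its action on $\fa/4\fa$, this group embeds in $\SL_2(\BZ/4\BZ)$, which has order $48$, and it preserves $\phi_t\circ j$ up to sign. Thus $G^2$ is modular for a subgroup of index $8$ in $\SL_2(\BZ)$. The product of its $8$ translates is a non-zero form of level one and weight $16$, with at least a double zero at $\tau_j$. Since $\tau_j$ is not an elliptic point and $2>16/12$, this contradicts the valence formula.
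\end{proof}

To deduce Theorem \ref{conj}, recall from \cite{Gr} that the Hecke character of $A/H$ is $\rho\circ N_{H/K}$. Here $\rho$ has conductor $\fq=(\beta)$, and $\rho((\alpha))/\alpha$ is the quadratic residue symbol of $\alpha$ modulo $\fq$. Let $\kappa$ be the quadratic character of $K(\sqrt{-\beta})/K$. Its conductor divides $4\fq$. It is ramified at $\fq$, so that on the units there it is also the quadratic residue symbol. Hence $\rho\kappa\chi$ satisfies the hypotheses of Proposition \ref{inert} for every character $\chi$ of $\Cl(K)$, and
$$
L(A^{(-\beta)}/H,1)=\prod_\chi|L(\rho\kappa\chi,1)|^2\neq0.
$$

\end{document}
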